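# Contact integrable billiards are Darboux cyclides

Claude

*Autonomous unpublished manuscript*

**Abstract.** The billiard map on light-like lines in pseudo-Euclidean space is a contact transformation, and inside an ellipsoid it is completely integrable. We find all analytic convex tables that are completely integrable with integrals meromorphic up to the boundary of the phase space. In every indefinite signature and every dimension at least three, they are the Darboux cyclides, a family of quartics strictly larger than the conformal images of ellipsoids.

A single invariant already suffices. If the map preserves a contact form, or equivalently a volume, that is smooth up to a power of the distance to the boundary, then the table is a cyclide and the map is completely integrable. The proofs use the points where the normal is light-like. Near them the reflection is an inversion in a very small sphere, and this forces the integrals to be algebraic.

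## 1. Introduction

Responding to a problem of V. Arnold, Khesin and Tabachnikov [17] defined complete integrability for contact maps. Their main example is the billiard on light-like lines inside an ellipsoid. This paper is motivated by the converse question, a contact version of Birkhoff's problem:

> For which convex tables is the light-like billiard completely integrable? For which does it preserve a contact form at all?

Let $V=\mathbb R^{p,q}$ with $p,q\ge1$ and $p+q=n+1\ge3$. A *table* is a closed connected real analytic hypersurface $S\subset V$ with positive definite second fundamental form. Let $N$ be the pseudo-Euclidean gradient of a defining function of $S$ that is negative inside. Put
$$Y=\{(x,v):\ x\in S,\ v\neq0,\ \langle v,v\rangle=0\},\qquad \varepsilon=\langle N,N\rangle,\qquad \mu=\langle N,v\rangle .$$
The set $\{\varepsilon=0\}\subset S$ is called the *tropic* [11]. It is not empty, because the Gauss map is onto.

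The manifold $Y$ carries two involutions. The first, $\iota$, keeps $v$ and moves $x$ to the other end of the chord with direction $v$. The second is the reflection
$$\sigma(x,v)=\Big(x,\ v-\frac{2\mu}{\varepsilon}N\Big),$$
defined off the tropic. The billiard map is $T=\sigma\circ\iota$, acting on the manifold with boundary $Y_-=\{\mu\le0\}$.

The interior of $Y_-$ is an open subset of the space $P^{2n}$ of scaled null lines. The form $\lambda=\langle v,dx\rangle$ is $T$-invariant, and $d\lambda$ is symplectic. Dividing by positive rescalings of $v$ gives a contact manifold on which $T$ is a contact map [16]. Its contact forms are $\lambda/H$, where $H>0$ is homogeneous of degree one in $v$. Such a form, or the volume it defines, is invariant exactly when $H\circ T=H$. No such $H$ need exist: the ball may return along a closed orbit with a greater speed [17].

An *integral* is a $T$-invariant function on $Y_-$ that is homogeneous of integer degree in $v$. Complete integrability in the sense of [17] is described by $n$ independent Poisson commuting integrals: the function $H$, and $n-1$ integrals of degree zero that define a co-Legendrian foliation. We allow arbitrary degrees.

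**Definition 1.** An integral is *meromorphic* if it is a ratio of real analytic functions near every point of $Y_-$, boundary points included. A contact form $\lambda/H$ is *tame* if $H=h|\mu|^s$, where $s\in\mathbb R$ and $h$ is a positive $C^\infty$ function on $Y_-$.

Thus a tame invariant contact form is the same thing as an invariant measure whose density is a smooth positive function times a power of the angle of incidence.

**Definition 2.** A *Darboux cyclide* is the zero set of a non-zero polynomial
$$a\langle x,x\rangle^2+\langle x,x\rangle\langle b,x\rangle+c(x),\qquad a\in\mathbb R,\quad b\in V,\quad \deg c\le2 .$$

**Theorem 1.1.** *For a table $S$ the following are equivalent.*

1. *$S$ lies on a Darboux cyclide.*
2. *$T$ preserves a tame contact form.*
3. *$T$ has $n$ commuting meromorphic integrals, independent almost everywhere.*
4. *$T$ has $n$ commuting $C^\infty$ integrals such that, for some point $x$ of the tropic, $dF_1\wedge\dots\wedge dF_n$ does not vanish to infinite order at $(x,N(x))$.*

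*In this case $T$ is a completely integrable contact map in the sense of [17], on the open dense set where the integrals are independent.*

The implication $2\Rightarrow3$ has no symplectic analog: every Euclidean billiard has an invariant measure of this kind. Also, the literal analog of Birkhoff's conjecture is false, since a general convex cyclide is not conformally equivalent to a quadric (Example 4.1).

In Section 2 we characterize cyclides by the existence of a function that is rational in $v$ and changes sign under $\iota$. In Section 3 we construct such a function from each of conditions 2–4. These arguments are local near one point of the tropic. Section 3.6 compares the theorem with earlier work and derives a consequence for the billiard on all lines. In Section 4 we integrate the billiard inside a cyclide.

## 2. Geometry of null chords

In this section and the next, $S$ is any germ of a real analytic hypersurface at a point $x_0$ where
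$$\varepsilon=0,\qquad \mathrm{II}(N,N)\ne0. \tag{1}$$
Here $\mathrm{II}(u,u)=\langle dN(u),u\rangle$; note that $N(x_0)$ is tangent to $S$. We fix $o=(x_0,v_0)\in Y$ with $v_0$ parallel to $N(x_0)$. Changing the sign of the metric if necessary, we assume $p\ge2$.

Analytic objects are complexified without change of notation. An analytic submanifold is *algebraic* if it is an open piece of an algebraic variety.

### 2.1 Tangent null lines

Let $\pi:Y\to P$ send a vector to its scaled line, and let $K\subset Y$ be the hypersurface $\mu=0$ near $o$. Where $\mu\ne0$, the map $\pi$ is a local diffeomorphism.

The manifold of all null vectors is locally the product of $P$ and a line with coordinate $t$. By (1) and the preparation theorem, its smooth hypersurface $Y$ is given near $o$ by
$$\tau^2=\rho,\qquad \tau=t-t_0,$$
where $t_0,\rho$ are functions on $P$ and $d\rho\neq0$. So $\pi$ has a fold along $K$, the involution $\iota$ is $\tau\mapsto-\tau$, and $\mu$ is $\tau$ times a unit.

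A tangent vector to $P$ at $\pi(x,v)$ is a pair $(\delta x,\delta v)$ with $\delta x\in V/v$ and $\delta v\in v^\perp$. It displaces the point $x+tv$ by $\delta x+t\,\delta v\in V/v$.

**Lemma 2.1.** *Let $(x,v)\in K$ and $\varepsilon(x)\neq0$.*

1. *The tangent space of $\pi(K)$ is $\{\langle N,\delta x\rangle=0\}$. Its symplectic orthogonal is spanned by $\chi=(0,N)$.*
2. *The displacements of $x+tv$ by vectors tangent to $\pi(K)$ fill $V/v$ if and only if $t\ne0$.*

*Consequently, if $\pi(K)$ is algebraic then so is $S$.*

**Proof.** The tangent space of the branch locus of a fold is the image of the differential. This gives the first claim. The second holds because $N$ is not parallel to $v$, so $N^\perp+v^\perp=V$.

By the second claim, $x$ is a rational function of the line and of the tangent hyperplane to $\pi(K)$. If $\pi(K)$ is algebraic, an open piece of $S$ is therefore the image of an algebraic manifold under a rational map. $\square$

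### 2.2 Reflection near the tropic

Put $x_0=0$ and $e_+=v_0$. Choose a real null vector $e_-$ with $\langle e_+,e_-\rangle=1$, and let $V'$ be the orthogonal complement of $e_\pm$. Since $p\geq2$, it contains a real vector $w_0$ with $\langle w_0,w_0\rangle=1$.

Rescaling $N$ does not affect $\sigma$. We rescale it, and parameterize null vectors, as follows:
$$N=e_++a(x)+b(x)e_-,\qquad v=r\big(e_++w-\tfrac12\langle w,w\rangle e_-\big),\qquad a,w\in V' .$$
Let $z=w-a(x)$. The point $o$ has coordinates $x=0$, $z=0$, $r=1$, and $\iota$ preserves $r$ and $w$. Since $d\varepsilon(N)=2\,\mathrm{II}(N,N)\ne0$ at $x_0$, we may use $\varepsilon$ as one of the coordinates on $S$.

**Lemma 2.2.** *One has $\mu=\frac r2(\varepsilon-\langle z,z\rangle)$, and $\sigma$ is the inversion*
$$z\mapsto\frac{\varepsilon z}{\langle z,z\rangle},\qquad r\mapsto \frac{\langle z,z\rangle}{\varepsilon}\,r .$$

**Proof.** We have $\varepsilon=2b+\langle a,a\rangle$ and $\mu=r(b+\langle a,w\rangle-\frac12\langle w,w\rangle)$, which gives the first formula. The $e_+$-component of the reflected vector is $r'=r-2\mu/\varepsilon=r\langle z,z\rangle/\varepsilon$. Its $V'$-component is $r'w'=rw-(r-r')a$, so $r'z'=rz$. $\square$

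Let $\mathcal M$ be the field of meromorphic germs on $S$ at $x_0$. Let $\mathcal R=\mathcal M(r,z)$ be the field of germs at $o$ that are *rational in the velocity*. The reflection acts on $\mathcal R$, whereas $\iota$ acts only on the larger field of all meromorphic germs at $o$. A germ $\varphi$ is *even* if $\varphi\circ\iota=\varphi$, and *odd* if $\varphi\circ\iota=-\varphi$.

### 2.3 Even functions

We use the Hurwitz–Weierstrass theorem: a holomorphic function in a polydisc that is rational in each variable separately is rational [6, Ch. IX]. It implies that a function meromorphic in a connected neighborhood of a line in $\mathbb{CP}^3$ is rational. Indeed, the function is rational on all nearby lines, and these can be used as coordinate lines.

**Lemma 2.3.** *A homogeneous even element $\psi\in\mathcal R$ is the pull-back of a rational function on $P$.*

**Proof.** Dividing by a power of $r$, assume that $\psi$ has degree zero, and pass to unscaled vectors and lines. Then $\psi$ is meromorphic on $S\times Q$, where $Q$ is the complex projective quadric of null directions.

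Take $x_1\in S$ close to $x_0$ with $\varepsilon(x_1)\ne0$. The line $z=tw_0$ closes up to a conic $C\subset Q$, cut out by the non-degenerate subspace $\Pi_1$ spanned by $N(x_1),e_-,w_0$. By Lemma 2.2, $\mu$ vanishes on $\{x_1\}\times C$ only at $t=\pm\sqrt{\varepsilon(x_1)}$.

Both of these points are close to $o$, so near them the even function $\psi$ descends through the fold. At the other points $\pi$ is locally invertible, and $\pi$ is injective on $\{x_1\}\times C$. Hence $\psi$ descends to a meromorphic function on a neighborhood of the compact curve $\pi(\{x_1\}\times C)$ in the space of null lines.

Regard this as a function $\tilde\psi(x,w)$, where $x$ ranges over a neighborhood of $x_1$ in $V\otimes\mathbb C$ and the direction is close to $C$. We prove separate rationality in a small polydisc where $\tilde\psi$ is holomorphic.

If $w'$ is close to $w_0$, the line $w+tw'$ closes up to a conic close to $C$. So $\tilde\psi(x,w+tw')$ is rational in $t$.

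Next fix $u_1\in\Pi_1$ not parallel to the directions $v$ under consideration. If $u$ is close to $u_1$, then $u$ and $v$ lie in a three-dimensional subspace $\Pi$ close to $\Pi_1$. Identify $\Pi$ with the symmetric $2\times2$ matrices, so that its null vectors are $ss^{T}$, and let $J$ be the standard skew matrix. Send the null line $x+m+\mathbb C\,ss^T$ to $[s:mJs]\in\mathbb{CP}^3$.

This identifies the null lines in $x+\Pi$ with a Zariski open subset of $\mathbb{CP}^3$, and the lines through $x$ form a projective line. The function $\tilde\psi$ is meromorphic near that line, hence rational on $\mathbb{CP}^3$. In particular, $\tilde\psi(x+tu,w)$ is rational in $t$.

The vectors $w'$ contain a basis of $V'$, and the vectors $u$ contain a basis of $V$. So $\tilde\psi$ is rational. It is constant along null lines, and therefore is a rational function on $P$. $\square$

### 2.4 Odd functions and cyclides

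We need the conformal model of $V$. Give $V\oplus\mathbb R^2$ the quadratic form $\langle x,x\rangle+2X_0X_\infty$, and put
$$X=\big(x,1,-\tfrac12\langle x,x\rangle\big),\qquad U=dX(v)=(v,0,-\langle x,v\rangle). \tag{2}$$
This embeds $V$ in a smooth projective quadric $\mathcal Q$ as the complement of the cone at infinity $X_0=0$. The null line $x+tv$ becomes $X+tU$.

By Klein's theorem [13, Ex. II.6.5], the ideal of an irreducible hypersurface in a smooth complex quadric of dimension at least three is generated by one form. Cyclides are the hypersurfaces given by forms of degree two.

**Proposition 2.4.** *If $\mathcal R$ contains a non-zero odd element $\varphi$, then $S$ lies on a cyclide.*

**Proof.** The terms of the Laurent expansion of $\varphi$ in $r$ are odd, so we may assume that $\varphi$ is homogeneous. By Lemma 2.3, $\varphi^2=\pi^*R$ with $R$ rational on $P$.

The order $m$ of $\varphi$ along $K=\{\tau=0\}$ is odd, and $R$ has the same order $m$ along $\pi(K)=\{\rho=0\}$. Since $m\neq0$, the hypersurface $\pi(K)$ is algebraic. By Lemma 2.1, so is $S$.

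Let $\bar S\subset\mathcal Q$ be the Zariski closure of $S$. It is irreducible; let $d$ be the degree of the form defining it. A generic line of $\pi(K)$ meets $\bar S$ with multiplicity exactly two at its tangency point $x$. Hence $d\ge2$.

Suppose that $d\geq3$. Then such a line $\ell$ meets $\bar S$ in another point $x'(\ell)$, which we choose holomorphically on an open subset of $\pi(K)$.

Generically this point is finite. Indeed, on $\pi(K)$ the quantities $\delta v\in v^\perp$ and $\langle\delta x,v\rangle$ are arbitrary. So the points $[U]$ fill an open subset of the cone at infinity, which is not contained in $\bar S$.

By Lemma 2.1, the image of $dx'$ together with $v$ spans $V$. Hence $\ell\mapsto x'(\ell)$ is generically a submersion to $\bar S$, and $\ell$ is transverse to $\bar S$ at $x'$.

Let $\bar Y$ be the variety of null vectors at finite points of $\bar S$. The points $(x'(\ell),v)$ fill an open piece of an irreducible divisor $D\subset\bar Y$ that dominates $\bar S$. At these points $\pi$ is a local isomorphism, so $\pi^*R$ has odd order $m$ along $D$. At its generic points $D$ is transverse to the fibers of $\bar Y\to\bar S$.

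It follows that, for all $x$ in a Zariski open subset of $\bar S$, the restriction of $R$ to the null cone at $x$ has a zero or a pole of odd order. This subset meets the germ $S$, where the restriction is the square of the rational function $\varphi(x,\cdot)$. This is a contradiction.

Thus $d=2$. Since $S$ is real, the quadratic form can be chosen real. $\square$

## 3. Completely integrable light-like billiards

A *local integral* is a homogeneous function $F$, given near $o$ on one closed side of $K$, such that $F\circ\sigma=F\circ\iota$ on the other side wherever both are defined. Every integral of $T$ restricts to a local integral.

Write $F=r^kf(x,z)$ and $G=F\circ\iota=r^kg(x,z)$. By Lemma 2.2,
$$g(x,z)=\left(\frac{\langle z,z\rangle}{\varepsilon}\right)^{k}f\left(x,\frac{\varepsilon z}{\langle z,z\rangle}\right). \tag{3}$$
This holds for all small real $(x,z)$ such that $\langle z,z\rangle/\varepsilon\in I$, where $I$ is $(\frac12,1)$ or $(1,2)$ according to the side.

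### 3.1 Meromorphic integrals

**Lemma 3.1.** *If a local integral $F$ is meromorphic at $o$, then $F,G\in\mathcal R$ and $F\circ\sigma=G$.*

**Proof.** Fix a generic real pair $(x,\zeta)$, with $x$ close to $x_0$, $\varepsilon(x)>0$, and $\zeta$ close to $w_0$. Put $z=t\zeta$ in (3).

The left side is meromorphic in a disc $|t|<\delta$ independent of $(x,\zeta)$. The right side is meromorphic for $|t|>C\varepsilon$, including $t=\infty$. They agree on a real interval where $t$ is comparable to $\sqrt\varepsilon$, and hence on the common annulus. So $g(x,t\zeta)$ is rational in $t$.

Now expand $g(x,t\zeta)=t^{j_0}\sum_{j\geq0}c_jt^j$. As $g$ is a ratio of power series, $c_j\in\mathcal M(\zeta)$. By Kronecker's criterion, a power series over a field is rational if and only if its Hankel determinants $\det(c_{i+j})_{0\le i,j\le m}$ vanish for all large $m$.

For almost every $(x,\zeta)$ as above they vanish for $m\ge m_0(x,\zeta)$. One value of $m_0$ serves a set of positive measure, so for $m\ge m_0$ they vanish identically. Thus $g(x,t\zeta)\in\mathcal M(\zeta,t)$, and $g\in\mathcal M(z)$.

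The same argument applies to $f$, and (3) becomes an identity in $\mathcal R$. $\square$

### 3.2 Smooth integrals

We use the fact that a formal power series algebraic over the ring of convergent series is convergent. This follows from Artin's approximation theorem [2].

**Lemma 3.2.** *If a local integral $F$ is $C^\infty$, then the Taylor series $\hat F,\hat G$ of $F,G$ at $o$ converge. They belong to $\mathcal R$, and $\hat F\circ\sigma=\hat G=\hat F\circ\iota$.*

**Proof.** In (3), scale $\varepsilon$ by $s^2$, and scale $z$ and the other coordinates on $S$ by $s$. This does not change $\langle z,z\rangle/\varepsilon$, and both sides are smooth in $s\ge0$. Each Taylor coefficient in $s$ involves finitely many monomials, so it gives an identity of rational functions.

Let $f_j,g_j$ be the parts of the Taylor series of $f,g$ that have degree $j$ in $z$; they are zero for $j<0$. Sorting the identities by degree in $z$ gives
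$$g_{2k-j}=\left(\frac{\langle z,z\rangle}{\varepsilon}\right)^{k-j}f_j,\qquad j\in\mathbb Z .$$
So both series are polynomials in $z$ of degree at most $2k$, with coefficients formal in $x$, and $\hat F\circ\sigma=\hat G$. It remains to prove convergence.

Consider either of the even series $\hat F+\hat G$ and $\hat F\hat G$, with its power of $r$ removed. It descends through the fold to a formal function of a null line. This is a series $\psi(x,w)$, where now $x=x_+e_++x'+x_-e_-$ ranges over $V$, and it satisfies
$$\big(\partial_{x_+}+w\cdot\partial_{x'}-\tfrac12\langle w,w\rangle\,\partial_{x_-}\big)\psi=0. \tag{4}$$
The restriction of $\psi$ to $S$ has degree at most some $m$ in $w$. We claim that the same holds for $\psi$.

Let $\psi_j$ be the part of degree $j$ in $x$, and argue by induction on $j$. Since $S$ is tangent to $x_-=0$, the inductive hypothesis shows that $\psi_j|_{x_-=0}$ has degree at most $m$ in $w$. Write $\psi_j=\sum_l x_-^l\psi_{jl}$. Then (4) reads
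$$(l+1)\langle w,w\rangle\,\psi_{j,l+1}=2(\partial_{x_+}+w\cdot\partial_{x'})\psi_{jl},$$
and the bound follows for every $l$.

Thus (4) is a homogeneous system with constant coefficients for finitely many series in $x$, the coefficients of $\psi$. Its symbol at a complex covector $\xi\neq0$ is multiplication by the non-zero polynomial $\xi_++w\cdot\xi'-\frac12\langle w,w\rangle\xi_-$, so it is injective.

The maximal minors of the symbol, regarded as differential operators, annihilate every unknown. By the Nullstellensatz, the ideal they generate contains all monomials in $\xi$ of high degree. Therefore $\psi$ is a polynomial.

So $\hat F+\hat G$ and $\hat F\hat G$ converge, and hence so do $\hat F$ and $\hat G$. $\square$

### 3.3 Invariant contact forms

**Proof of $2\Rightarrow1$ in Theorem 1.1.** Let $H=h|\mu|^s$ be invariant. We have $\mu\circ\sigma=-\mu$ and $\mu\circ\iota=-u\mu$, with $u$ analytic and positive. Hence $h\circ\sigma=u^s\,h\circ\iota$.

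This is a relation of the form (3), with the real exponent $k=1-s$ and with $f,g$ continuous and positive at $o$. Let $(x,z)$ tend to zero with $\langle z,z\rangle/\varepsilon=\theta\in I$ fixed. We get $g(0,0)=\theta^{1-s}f(0,0)$ for all $\theta\in I$, so $s=1$.

Therefore $H$ is a smooth integral, and $dH(o)$ is a non-zero multiple of $d\mu$. By Lemma 3.2, $\hat H-\hat H\circ\iota$ is an odd element of $\mathcal R$. Its differential at $o$ is $2\,dH\ne0$. By Proposition 2.4 the germ of $S$ lies on a cyclide, and by analyticity so does $S$. $\square$

The argument also gives an obstruction of infinite codimension for tables that are not analytic.

**Proposition 3.3.** *If a table of class $C^\infty$ has a tame invariant contact form, then at each point of the tropic it has contact of infinite order with a cyclide.*

**Proof.** As above, $s=1$. The proof of Lemma 3.2, apart from its last sentence, uses only the Taylor series of $S$. It shows that $\hat H+\hat H\circ\iota$ and $\hat H\cdot(\hat H\circ\iota)$ are pull-backs of rational functions on $P$, regular at $\pi(o)$. The second of these is formally $\rho$ times a unit. So $\pi(K)$ has the Taylor series of a smooth algebraic hypersurface.

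As in Lemma 2.1, the tangency point is given by a rational map on this hypersurface. The map has rank at most $n$, because its expansion takes values in the formal hypersurface $S$. Hence a non-zero polynomial vanishes on the Taylor series of $S$, and this series converges.

On the resulting analytic germ, $\hat H-\hat H\circ\iota$ converges and is a non-zero odd element of $\mathcal R$. Proposition 2.4 applies. $\square$

### 3.4 An integrable table is algebraic

Assume condition 3 or 4 of Theorem 1.1. Lemmas 3.1 and 3.2 give independent commuting homogeneous elements $F_1,\dots,F_n\in\mathcal R$ with $F_i\circ\sigma=F_i\circ\iota$. In the smooth case they are the Taylor series of the integrals. These commute because $\mu$ times the Poisson bivector is analytic on $Y$.

If some $F_i$ is not even, then $F_i-F_i\circ\sigma$ is a non-zero odd element, and Proposition 2.4 finishes the proof. So, by Lemma 2.3, we assume from now on that *the $F_i$ are rational functions on $P$ whose pull-backs are $\sigma$-invariant*. Write $F=(F_1,\dots,F_n)$.

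**Lemma 3.4.** *The germ $S$ is algebraic.*

**Proof.** By Lemma 2.1 we may assume that $\pi(K)$ is Zariski dense in $P$. At a generic point of $\pi(K)$, the map $F$ is then a submersion with Lagrangian fibers.

The reflection fixes the corresponding point of $K$ and reverses the tangent vector $(0,N)$. Hence $dF(\chi)=0$, that is,
$$\chi=\sum a_i\operatorname{sgrad}F_i .$$
The fiber is therefore tangent to $\chi^\perp=T\pi(K)$. So $\pi(K)$ is locally given by an equation $\beta(F)=0$, and $[a]=[d\beta]\in\mathbb{CP}^{n-1}$ is locally constant on the fibers.

Embed the generic part of $K$ by $(x,v)\mapsto(x,[N],v,[a])$, and let $\mathcal K$ be its Zariski closure. Consider the maps
$$p_1=(x,[N]),\qquad p_2=(F,[a]).$$
Replace $\mathcal K$ by a smooth dense Zariski open subset on which $\langle N,N\rangle\neq0$, the $F_i$ are regular with independent differentials on $P$, and $p_1,p_2$ have constant rank. Call the points of $K$ in this subset *good*.

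The relations
$$\langle v,v\rangle=\langle N,v\rangle=0,\qquad \textstyle\sum a_i\operatorname{sgrad}F_i\parallel(0,N)$$
hold on all of $\mathcal K$. They show that $(x,[N],v)$ determines $[a]$, so the fibers of $p_1$ have dimension at most $n-1$. They also show that the scaled line and $[a]$ determine $(x,[N])$, since $x$ is the only point of the line that $(0,N)$ does not displace. So the fibers of $p_2$ have dimension at most $n$.

Both dimensions are attained inside $K$. Thus *near a good point, the fibers of $p_1$ and $p_2$ through points of $K$ stay in $K$*.

Let $S^*$ be the set of $x\in S$ at which the good vectors $v$ span $T_xS$. It is open. It is non-empty because, for almost all $x$, the good vectors are dense in the part of the sphere $\langle z,z\rangle=\varepsilon$ near $z=0$. For $n=2$ this part consists of both points of the sphere.

Take a holomorphic immersion $\gamma$ of a ball in $\mathbb C^m$ into $S^*$ such that $\gamma$ and $[N\circ\gamma]$ are algebraic functions, with $m\ge0$ maximal. Suppose that $m<n$. Choose a good vector $v$ at $\gamma(0)$ that is not tangent to $\gamma$. Solving the above relations, lift $\gamma$ to an algebraic map into $K\subset\mathcal K$ through $(\gamma(0),v)$.

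The tangent vector of $K$ that corresponds to $\chi$ is $(cv,N)$, where $c\,\mathrm{II}(v,v)+\varepsilon=0$. In particular $c\ne0$. This vector is tangent to the fiber of $p_2$.

Straighten the fibers of $p_2$ by algebraic local coordinates on $\mathcal K$, and translate the lift of $\gamma$ along them in the direction of this vector. The resulting algebraic map of $m+1$ variables stays in $K$. Its projection to $S^*$ is an immersion, and $[N]$ is algebraic along it. This contradicts maximality. So $m=n$. $\square$

### 3.5 Commuting fields and an odd function

The reflection commutes with the fields $\operatorname{sgrad}F_i$, so it acts on their invariant manifolds like a translation. An involutive translation has order at most two, and this should produce further invariants. The next lemma makes this precise without any compactness assumption.

**Lemma 3.5.** *Let $\pi:Z\to W$ be a dominant rational map of irreducible complex varieties, and let $\sigma$ be a birational involution of $Z$. Let $\omega_1,\dots,\omega_n$ be closed rational 1-forms on $W$ such that $\omega_1\wedge\dots\wedge\omega_n\neq0$ and each $\pi^*\omega_i$ is $\sigma$-invariant. Then $W$ has $n$ algebraically independent rational functions whose pull-backs are $\sigma$-invariant.*

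**Proof.** There exist a connected commutative algebraic group $A$, a rational map $\alpha:W\to A$, and invariant 1-forms $\eta_i$ with $\alpha^*\eta_i=\omega_i$. This is the theory of generalized Albanese varieties [21, 9], and we recall the construction.

Shrink $W$ so that it is smooth and affine and the forms are regular. Its semi-abelian Albanese variety $A_0$ has the same $H^1(\cdot,\mathbb C)$ as $W$. On the universal vector extension $A_1$ of $A_0$, every class in $H^1$ is represented by an invariant form. Since $W$ is affine, the Albanese map lifts to $A_1$. By the algebraic de Rham theorem, $\omega_i$ differs from the pull-back of an invariant form by $dg_i$, with $g_i$ regular. Take $A=A_1\times\mathbb C^n$, with the $g_i$ as the last components of $\alpha$.

Put $\delta=\alpha\pi\sigma-\alpha\pi:Z\to A$. Then $\delta^*\eta_i=0$. The differences $\delta(z)-\delta(z')$ generate a connected algebraic subgroup $A'$, and a sum of sufficiently many of them defines a dominant map from a power of $Z$ to $A'$. This map pulls $\eta_i$ back to zero. So the $\eta_i$ vanish on $A'$, and we may replace $A$ by $A/A'$.

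Now $\delta$ is constant. Since $\delta\circ\sigma=-\delta$, we have $2\delta=0$. Thus $2\alpha\pi$ is $\sigma$-invariant. The map $2\alpha$ pulls $\eta_i$ back to $2\omega_i$, so it has rank at least $n$. $\square$

Fix $o'\in K$ close to $o$ with $\varepsilon\neq0$. There $T$ is a germ of a biholomorphism.

**Lemma 3.6.** *A meromorphic germ $\varphi$ at $o'$ that is algebraic over the field of $T$-invariant germs is $T$-invariant.*

**Proof.** The germs $\varphi\circ T^i$ are roots of one polynomial, so $\varphi\circ T^j=\varphi$ for some $j\ge1$. Suppose that $\varphi\circ T-\varphi=\mu^mu$, with $u$ generically finite and non-zero on $K$. On $K$ we have $T=\mathrm{id}$ and $(\mu\circ T)/\mu=1$. Summing over $j$ iterates gives $0=\mu^m(ju+O(\mu))$, a contradiction. $\square$

**Proof of $3\Rightarrow1$ and $4\Rightarrow1$.** By Lemma 3.4, $Y$ is an open piece of an irreducible variety $\bar Y$. Its function field $E$ is a finite extension of $\mathbb C(P)$. It embeds in $\mathcal R$ and in the field of germs at $o'$, and $\sigma$ acts on it.

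Let $E_0$ be the algebraic closure of $\mathbb C(F_1,\dots,F_n)$ in $E$. It is preserved by $\sigma$. By Lemma 3.6, every $\varphi\in E_0$ satisfies $\varphi\circ\sigma=\varphi\circ\iota$ at $o'$, and by continuation at $o$. If $\sigma$ moves some $\varphi\in E_0$, then $\varphi-\varphi\circ\sigma$ is a non-zero odd element of $\mathcal R$, and Proposition 2.4 completes the proof.

Suppose that $\sigma$ is trivial on $E_0$. Then the field $L\subset E$ generated by $E_0$ and $\mathbb C(P)$ consists of even functions.

The fields $\operatorname{sgrad}F_i$ extend to commuting derivations of $E$ over $E_0$, and they form a basis of the derivations of $L$ over $E_0$. They commute with $\sigma$, because $\sigma$ preserves $\lambda$ and the $F_i$. So the dual forms $\omega_i\in\Omega^1_{L/E_0}$ are closed, and their images in $\Omega^1_{E/E_0}$ are $\sigma$-invariant.

Since $E_0$ is algebraically closed in $E$, the rings $L\otimes_{E_0}\bar E_0\subset E\otimes_{E_0}\bar E_0$ are function fields of irreducible varieties over $\bar E_0$. The field $\bar E_0$ is abstractly isomorphic to $\mathbb C$, so Lemma 3.5 applies to them.

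Let $L^\sigma$ be the subfield of $\sigma$-invariant elements of $L$. The $\sigma$-invariant part of $L\otimes\bar E_0$ is $L^\sigma\otimes\bar E_0$. Therefore $L^\sigma$ has transcendence degree $n$ over $E_0$, and $E$ is algebraic over $L^\sigma$.

The elements of $L^\sigma$ are invariant under both involutions, hence under $T$. By Lemma 3.6, all of $E$ is $T$-invariant. This is absurd, since $T$ moves the foot point $x$. $\square$

### 3.6 Previous work and generalizations

Integrability of pseudo-Euclidean ellipsoidal billiards is due to Khesin and Tabachnikov [16, 17]. It was developed further by Dragović and Radnović [8] and, for symmetric quadrics, by B. and V. Jovanović [15].

The closest converse known to us is due to M. Arnold and Tabachnikov [1]. They show that a Euclidean table with a normal field satisfying $\mu\circ\iota=-\mu$ on *all* chords is an ellipsoid. In condition 2 only null chords are available, and the factor $h$ may depend on the direction in an arbitrary smooth way. Berger [3] and, in the pseudo-Euclidean case, Fierobe [10] characterize quadrics in dimension at least three by the existence of a caustic.

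For Euclidean plane tables, the polynomial Birkhoff conjecture was proved in the works of Bolotin [7], Bialy and Mironov [4], and Glutsyuk [12]. There the algebraic dependence on the velocity is a hypothesis, and the proof analyzes singular points of a complex curve. Here the tropic supplies the algebraic dependence, and Proposition 2.4 and Lemma 3.5 replace the analysis of singularities. For curves, generalized Jacobians were used to study correspondences preserving a 1-form by Hrushovski and Itai [14]. The last step of Lemma 3.2 is the usual finite type argument for conformal Killing tensors.

The recent preprints [20] prove the near-boundary Birkhoff conjecture in the Euclidean plane for merely continuous foliations. Theorem 1.1 concerns a different system and assumes more regularity. Its hypotheses at the boundary of $Y_-$ are used in an essential way. We do not know whether they can be dropped, or whether $2\Rightarrow1$ holds globally for $C^\infty$ tables.

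Since the proof needs only (1), it also applies to the billiard on all lines. In the next statement, integrals are homogeneous functions of all non-zero inward or tangent vectors.

**Corollary 3.7.** *Let $S$ be a table in $\mathbb R^{p,q}$ with $p,q\geq1$, the Lorentz plane included. If its billiard has $p+q$ independent commuting meromorphic integrals, the energy among them, then $S$ is an ellipsoid.*

**Proof.** The cylinder $S\times\mathbb R$, in the metric $\langle dx,dx\rangle-dt^2$, satisfies (1) over the tropic of $S$. The integrals pull back to $p+q$ independent commuting meromorphic local integrals of its light-like billiard. So the cylinder lies on a cyclide.

In the equation of this cyclide, the coefficients of $t^4,t^3,t^2,t$ vanish on $S$. Since $S$ is not flat, this removes the quartic and cubic terms and the dependence on $t$. Hence $S$ lies on a quadric. $\square$

## 4. The billiard inside a cyclide

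It remains to derive conditions 2–4 from condition 1. In the notation (2), a cyclide is given by $\Phi(x)=\frac12\langle BX,X\rangle=0$, where $B$ is a non-scalar self-adjoint operator on $V\oplus\mathbb R^2$.

### 4.1 An invariant contact form

**Example 4.1.** For small $\delta$, the cyclide
$$\sum \frac{x_i^2}{a_i^2}+\delta\langle x,x\rangle^2=1$$
has a component that is a table close to the ellipsoid. The eigenvalues of $B$ are proportional to the numbers $a_i^{-2}$, taken with the signs of the metric, and $\pm2\sqrt{-\delta}$. If they are distinct, $B$ has no null eigenvector, so the complex cyclide is smooth in $\mathcal Q$. A quadric is singular at the vertex of the cone at infinity. So this table is not conformally equivalent to a quadric.

**Lemma 4.2.** *Let a table $S$ lie on the cyclide $\Phi=0$. Then $d\Phi\ne0$ on $S$. For $N=\operatorname{grad}\Phi$, the tame form $\lambda/|\mu|$ is $T$-invariant.*

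**Proof.** The restriction of $\Phi$ to a null line has degree at most two. Suppose that $d\Phi$ vanishes at a point of $S$, taken as the origin. On each null chord from the origin, $\Phi$ has a double root and another root. So $\Phi$ vanishes on the null cone, and
$$\Phi=\langle x,x\rangle\big(a\langle x,x\rangle+\langle b,x\rangle+c_0\big).$$
One of the two factors vanishes on $S$. It is affine on null lines, so it vanishes on all null chords, and hence identically. This is a contradiction.

The derivatives of a quadratic polynomial at its two roots are opposite. Hence $\mu\circ\iota=-\mu=\mu\circ\sigma$. $\square$

This proves $1\Rightarrow2$. For an ellipsoid, $\mu$ is the Joachimsthal integral used in [17].

### 4.2 Commuting integrals

The integrals are attached to the classical confocal family of cyclides [5], in the manner of Moser [19]. Put
$$R_\kappa(\cdot,\cdot)=\langle(\kappa-B)^{-1}\cdot,\cdot\rangle,\qquad I_\kappa=R_\kappa(X,U)^2-R_\kappa(X,X)R_\kappa(U,U).$$
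The function $I_\kappa$ depends only on $X\wedge U$, so it is defined on $P$.

As $X$ and $U$ span a null plane, $I_\kappa=O(\kappa^{-4})$ at infinity. Together with Jacobi's formula for the minors of an inverse matrix, this gives
$$\det(\kappa-B)\,I_\kappa=F_1\kappa^{n-1}+\dots+F_n,$$
where the $F_i$ are quadratic in $v$ and polynomial in $B$. On $Y$ we have $F_1=\langle BX,U\rangle^2=\mu^2$.

**Lemma 4.3.** *The $F_i$ commute, and they are invariant under reflection in the cyclide. They are independent if $B$ has simple spectrum.*

**Proof.** At a point of the cyclide, $dX(N)\equiv BX$ modulo $X$. So the reflection adds to $U$ a combination of $X$ and $D=(\kappa-B)X$. We have
$$R_\kappa(D,X)=\langle X,X\rangle=0,\qquad R_\kappa(D,U)=\langle X,U\rangle=0,\qquad R_\kappa(D,D)=-\langle BX,X\rangle=0 .$$
So $I_\kappa$ does not change.

Let $B$ have simple eigenvalues $b_i$. In a complex orthonormal eigenbasis,
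$$I_\kappa=-\sum_{i<j}\frac{M_{ij}^2}{(\kappa-b_i)(\kappa-b_j)},\qquad M_{ij}=X_iU_j-X_jU_i .$$
The $M_{ij}$ are the Hamiltonians of the conformal vector fields and satisfy the relations of $\mathfrak{so}(n+3)$. These expressions are Manakov's quadratic integrals, which commute for all values of $\kappa$ [18]. By continuity, the $F_i$ commute for every $B$.

Still assuming simple spectrum, take a generic complex null vector $X$. The function $R_\kappa(X,X)=\sum X_i^2/(\kappa-b_i)$ has $n+1$ simple zeros $\kappa_j$. The vectors $X^{(j)}=(\kappa_j-B)^{-1}X$ lie in $X^\perp$. They are pairwise orthogonal by the resolvent identity, and they are not null because the zeros are simple. So they form a basis of $X^\perp/X\cong V\otimes\mathbb C$.

Since $I_{\kappa_j}=\langle X^{(j)},U\rangle^2$, the values of the $F_i$ determine $v$ at this point up to finitely many choices. The null cone has dimension $n$, so the $F_i$ are independent. $\square$

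For degenerate cyclides, such as ellipsoids with a large symmetry group, the $F_i$ may be dependent. We treat all cases at once by a device of Poincaré, also used by Ziglin [22].

**Proposition 4.4.** *Every table lying on a cyclide has $n$ independent commuting integrals that are polynomial in $X\wedge U$, the first of them being $\mu^2$.*

**Proof.** Join $B$ to a real self-adjoint operator with simple spectrum by a line $B_t$, with $B_0=B$. We obtain commuting homogeneous functions $F_i(t)$, polynomial in $t$ and invariant under reflection in the cyclide of $B_t$. The form $dF_1\wedge\dots\wedge dF_n$ on $P$ vanishes at $t=0$ to a finite order $m$.

If $m>0$, the functions $F_i(0)$ satisfy a polynomial relation. Choose a real weighted homogeneous relation $\Psi$ of least degree. It involves a variable with index $j\ge2$, because $F_1(0)$ is not constant. By minimality, $\partial_j\Psi(F(0))\neq0$.

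Replace $F_j(t)$ by $\Psi(F(t))/t$. The new functions are polynomial, homogeneous and commuting, they are invariant for $t\ne0$, and $m$ has dropped by one. After finitely many steps the $F_i(0)$ are independent.

By Lemma 4.2, each point of $S$ with its normal is a limit of points and normals of the cyclides of $B_t$. So the $F_i(0)$ are invariant under reflection in $S$. $\square$

This proves $1\Rightarrow3$ and $1\Rightarrow4$.

Finally, let $H=|\mu|$ and $f_i=F_i/H^{\deg F_i}$ for $i=2,\dots,n$. These are $n-1$ commuting integrals of degree zero, and they commute with $H$. Where they are independent, they define a co-Legendrian foliation to which the Reeb field of $\lambda/H$ is tangent [17, Section 3.4]. The map $T$ preserves this form and the functions $f_i$, so it is a completely integrable contact map. This completes the proof of Theorem 1.1.

## References

1. M. Arnold, S. Tabachnikov. *Remarks on Joachimsthal integral and Poritsky property.* arXiv:2009.04988.
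2. M. Artin. *On the solutions of analytic equations.* Invent. Math. **5** (1968), 277–291.
3. M. Berger. *Seules les quadriques admettent des caustiques.* Bull. Soc. Math. France **123** (1995), 107–116.
4. M. Bialy, A. Mironov. *Angular billiard and algebraic Birkhoff conjecture.* Adv. Math. **313** (2017), 102–126.
5. M. Bôcher. *Ueber die Reihenentwickelungen der Potentialtheorie.* Teubner, Leipzig, 1894.
6. S. Bochner, W. T. Martin. *Several complex variables.* Princeton Univ. Press, 1948.
7. S. Bolotin. *Integrable Birkhoff billiards.* Moscow Univ. Mech. Bull. **45** (1990), no. 2, 10–13.
8. V. Dragović, M. Radnović. *Ellipsoidal billiards in pseudo-Euclidean spaces and relativistic quadrics.* Adv. Math. **231** (2012), 1173–1201.
9. G. Faltings, G. Wüstholz. *Einbettungen kommutativer algebraischer Gruppen und einige ihrer Eigenschaften.* J. Reine Angew. Math. **354** (1984), 175–205.
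10. C. Fierobe. *Only quadrics have pseudo-caustics.* arXiv:2306.06757.
11. D. Genin, B. Khesin, S. Tabachnikov. *Geodesics on an ellipsoid in Minkowski space.* Enseign. Math. **53** (2007), 307–331.
12. A. Glutsyuk. *On polynomially integrable Birkhoff billiards on surfaces of constant curvature.* J. Eur. Math. Soc. **23** (2021), 995–1049.
13. R. Hartshorne. *Algebraic geometry.* Springer, 1977.
14. E. Hrushovski, M. Itai. *On model complete differential fields.* Trans. Amer. Math. Soc. **355** (2003), 4267–4296.
15. B. Jovanović, V. Jovanović. *Virtual billiards in pseudo-Euclidean spaces: discrete Hamiltonian and contact integrability.* arXiv:1510.04037.
16. B. Khesin, S. Tabachnikov. *Pseudo-Riemannian geodesics and billiards.* Adv. Math. **221** (2009), 1364–1396.
17. B. Khesin, S. Tabachnikov. *Contact complete integrability.* arXiv:0910.0375.
18. S. Manakov. *Note on the integration of Euler's equations of the dynamics of an n-dimensional rigid body.* Funct. Anal. Appl. **10** (1976), 328–329.
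19. J. Moser. *Geometry of quadrics and spectral theory.* The Chern Symposium 1979, 147–188. Springer, 1980.
20. OpenAI. *Continuous phase foliations create analytic caustic collars* and *Rigidity of smooth billiards with a continuous caustic collar.* Preprints, September 2026, github.com/openai/math.
21. J.-P. Serre. *Morphismes universels et différentielles de troisième espèce.* Séminaire Chevalley **4** (1958–59), exp. 11.
22. S. Ziglin. *Branching of solutions and nonexistence of first integrals in Hamiltonian mechanics. I.* Funct. Anal. Appl. **16** (1982), 181–189.
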